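\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{teo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\z}{\mathsf{z}}
\newcommand{\y}{\mathsf{y}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\qq}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Finite-time blow-up for the unforced 2D Euler equations with the velocity prescribed on the inflow boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\bigskip

\textbf{Abstract.} We study an ideal fluid passing through a plane annulus or a periodic channel, with no external force. The whole velocity vector is given where the fluid enters, and its normal component where it leaves. Global solvability of this problem has been open since the local theory of Kazhikhov. We show that it fails: there are $C^\infty$ initial and boundary data for which the velocity becomes unbounded in finite time. The boundary data are smooth for all times and arbitrarily close to those of a steady potential flow. The singularity is produced by an infinite sequence of unstable shear layers, which the flow itself creates at the inlet.

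\section{Statement of the problem}

Let an ideal incompressible fluid pass through a bounded two-dimensional domain $\Omega$ with boundary $\Gamma$ and outer normal $\mathsf n$. Its velocity and pressure satisfy
\begin{gather}
\mathbf v_t+(\mathbf v\cdot\nabla)\mathbf v+\nabla p=0,\qquad \operatorname{div}\mathbf v=0\qquad\text{in }\Omega,\label{E1}\\
\mathbf v|_{t=0}=\mathbf v_0,\qquad \mathbf v\cdot\mathsf n=a\quad\text{on }\Gamma,\qquad \int_\Gamma a=0 .\label{E2}
\end{gather}
We write $\Gamma^-$ for the inlet, where $a<0$, and $\Gamma^+$ for the outlet, where $a>0$. One more condition is needed on $\Gamma^-$. Following Chemetov and Antontsev \cite{CA}, we distinguish three choices.

\begin{description}
\item[The vorticity is given.] Yudovich \cite{Yu} proved global solvability. See Noisette, Sueur \cite{NS} for uniqueness with bounded vorticity, and Kukavica, O\.za\'nski, Xu \cite{KOX} for global Gevrey solutions.

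\item[The Navier slip condition is given.] The entering vorticity is then an affine function of the velocity. Global solutions with vorticity in $L_p$, $p\in(2,\infty]$, were constructed in \cite{CA}.

\item[The whole velocity is given,] that is,
\begin{equation}
\mathbf v=\mathbf b\qquad\text{on }\Gamma^- .\label{E3}
\end{equation}
This is the condition selected by the inviscid limit of the Navier--Stokes equations with Dirichlet data (Temam, Wang \cite{TW}).
\end{description}

Local solvability of \eqref{E1}--\eqref{E3} is due to Kazhikhov \cite{Ka}, \cite{AKM}. It was developed by Petcu \cite{Pe} and by Gie, Kelliher, Mazzucato \cite{GKM}, who treat multiply connected domains and arbitrary smoothness. Linear instabilities in an annulus were found by Ilin, Morgulis \cite{IM}. Whether two-dimensional solutions exist for all times is recorded as an open question in \cite{CA} and again in \cite{GKM}. The difficulty is that the entering vorticity contains the tangential derivative of the pressure, so it depends quadratically and nonlocally on the solution.

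In the present paper we answer this question in the negative. The mechanism is as follows. Near one point of the inlet the flow consists of $k$ shear layers, each much thinner than the one above it. The top layer is unstable, and an extremely small change of the boundary data starts a growing wave in it. When the wave has reached a small relative amplitude $\eta$, its pressure has done two things. It has multiplied the velocities in the lower layers by a factor $1+O(\eta)$, and it has created from the entering fluid a new, thinnest layer of relative strength $\eta$. The next layer then takes over, on a much shorter time scale. Each layer is amplified $k-1$ times before its turn comes. For large $k$ this makes up for its weakness at birth and drives it to a universal unstable shape, so the process never stops.

Several tools come from elsewhere. Singularities made of layers on separated scales were introduced by C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CM}. A finite two-scale expansion followed by an exact correction is also the scheme of the recent construction of OpenAI for the three-dimensional equations; see Zheng \cite{Zh}, and also \cite{ABC}. Those singularities rest on vortex stretching, which is absent here. Our treatment of a growing wave uses ideas of Grenier \cite{Gr} and norms like those of Duchon, Robert \cite{DR}. The coordinates are semi-Lagrangian, as in Zakharov \cite{Za}. They allow analyticity in one variable only; compare \cite{CKV}.

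\textit{The plan of the article is the following.}

In section \ref{S2} we state the main result, rewrite the equations and formulate one step of the construction (Theorem \ref{step}).

In section \ref{S3} we build an approximate solution containing one new wave. In section \ref{S4} we correct it to an exact solution, changing the boundary velocity by a negligible amount.

In section \ref{S5} we show that the steps can be repeated indefinitely, and we pass to the limit.

\section{Main and Auxiliary Results}\label{S2}

\subsection{Notations and Main Result}

The domain $\Omega$ is either the annulus $\{1<|\mathbf x|<2\}$, with $\mathbf e:=\mathbf x/|\mathbf x|^2$, or the channel $(\mathbb R/2\pi\mathbb Z)\times(0,3/2)$, with $\mathbf e:=(0,1)$. The field $\mathbf e$ is a steady potential flow. It enters through one component $\Gamma^-$ of the boundary and leaves through the other, $\Gamma^+$.

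\begin{teo}\label{main}
Let $l\in\mathbb N$ and $\varepsilon_0\in(0,1/4)$. There exist $T_*\in(0,\varepsilon_0)$ and data
$$
\mathbf v_0\in C^\infty(\overline\Omega),\qquad a\in C^\infty(\Gamma\times[0,\infty)),\qquad \mathbf b\in C^\infty(\Gamma^-\times[0,\infty)),
$$
with $\int_\Gamma a=0$, $\mathbf b\cdot\mathsf n=a$ on $\Gamma^-$, and
$$
\|\mathbf v_0-\mathbf e\|_{L_2}+\|a-\mathbf e\cdot\mathsf n\|_{C^l}+\|\mathbf b-\mathbf e\|_{C^l}\leqslant\varepsilon_0,
$$
such that the following holds.

1) The problem \eqref{E1}--\eqref{E3} has a solution $\mathbf v\in C^\infty(\overline\Omega\times[0,T_*))$.

2) For some $C_*>1$ and all $t$ close to $T_*$,
$$
C_*^{-1}|\log(T_*-t)|^{1/2}\leqslant\log\|\mathbf v(t)\|_{L_\infty(\Omega)}\leqslant C_*|\log(T_*-t)|^{1/2}.
$$
Also $\|\operatorname{rot}\mathbf v(t)\|_{L_p(\Omega)}\to\infty$ as $t\to T_*$, for every $p\in(2,\infty]$.

3) The problem has no solution in $L_\infty(0,T_*;W^1_p(\Omega))$ for any $p>2$.
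\end{teo}

\begin{remark}
The normal velocity stays away from zero, and the inlet does not touch the outlet. The boundary data are produced by the construction and depend on time. We do not decide whether blow-up can occur with exactly stationary boundary data.
\end{remark}

From now on time is shifted, so that the motion starts at $t=-T_*$ and blows up at $t=0$.

\subsection{The equations in the age variable}

In the channel let $(x,y)$ be Cartesian coordinates and $\kappa=0$. In the annulus let $x$ be the polar angle, $y=(|\mathbf x|^2-1)/2$ and $\kappa=1$. In both cases $0<y<L:=3/2$, the area element is $dx\,dy$, the metric is $g\,dx^2+g^{-1}dy^2$ with $g=1+2\kappa y$, and $\mathbf e=\partial_y$. We write $\mathbf v=u\,\partial_x+(1+v)\,\partial_y$.

We describe the fluid by curves $y=h(t,x,\sigma)$, $0\leqslant\sigma\leqslant L$. Near the inlet, $\sigma$ is the time elapsed since the particles of the curve entered. We call $\sigma$ the \textit{age} and $s:=\sigma-t$ the \textit{label}. Fix a smooth $\beta(\sigma)\in[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,L]$. With $g=1+2\kappa h$, put
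\begin{gather*}
J=h_\sigma,\qquad \dd=\partial_t+\partial_\sigma,\qquad D=\dd+\beta u\,\partial_x,\\
\w=gu-iv,\qquad \z=x+i\int_0^h\frac{dy}{1+2\kappa y},\qquad \{f_1,f_2\}=f_{1\sigma}f_{2x}-f_{1x}f_{2\sigma}.
\end{gather*}

\begin{definition}
A \underline{flow} is a smooth real solution $(h,u,v,q)$, periodic in $x$, of
\begin{equation}
Dh=1+\beta v,\qquad \dd q+(\beta uq)_x=0,\qquad \{\w,\z\}+q=0,\label{C}
\end{equation}
such that $J>0$, $h=0$ at $\sigma=0$, $h=\sigma$ for $s\geqslant5/4$, $q=0$ for $s\geqslant1/4$, and $\oint\w\,dx=0$ at $\sigma=L$. Its vorticity is $\omega:=q/J$. Only times $|t|<1/8$ are considered.
\end{definition}

Let $\Upsilon=gu\,dx+g^{-1}v\,dh$ be the one-form of $\mathbf v-\mathbf e$. Then
\begin{equation}
\w\,d\z=\Upsilon+i(u\,dh-v\,dx),\qquad d(\w\,d\z)=-\{\w,\z\}\,dx\wedge d\sigma .\label{forms}
\end{equation}
Put $Q=\frac12(gu^2+v^2/g)$ and $A=D(v/g)-\kappa\beta(u^2-v^2/g^2)$. For any function $p$ put
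$$
E_2=D(gu)+h_xA+p_x,\qquad E_3=JA+\beta'Q+p_\sigma .
$$
If $Dh=1+\beta v$, the Lie derivative of $\Upsilon$ along $D$ is
\begin{equation}
\begin{split}
\mathcal L_D\Upsilon&=D(gu)\,dx+D(v/g)\,dh+gu\,d(\beta u)+g^{-1}v\,d(\beta v)\\
&=d(\beta Q-p)+E_2\,dx+E_3\,d\sigma .
\end{split}\label{Lie}
\end{equation}

\begin{lemma}\label{equiv}
A flow defines a smooth solution of \eqref{E1} in $\overline\Omega$. There are periodic functions $\psi,p$ with
\begin{equation}
\dd h=1-\beta\psi_x,\qquad v=uh_x-\psi_x,\qquad \psi_\sigma=Ju,\qquad E_2=E_3=0 .\label{P}
\end{equation}
\end{lemma}

\pf By \eqref{forms}, the form $u\,dh-v\,dx$ is closed and has no period, so it equals $d\psi$. Also $d\Upsilon=q\,dx\wedge d\sigma$. The second equation of \eqref{C} says that $\mathcal L_D\Upsilon$ is closed. Its period is zero, since the period of $\Upsilon$ vanishes near $\sigma=L$ at all times. This gives $p$. Finally, $D$ is the material derivative wherever $d\Upsilon\neq0$. Hence $\partial_t\Upsilon+\iota_{\mathbf v}d\Upsilon$ is exact in Eulerian coordinates, which is \eqref{E1}. \qq

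\subsection{Useful results on the Rayleigh equation}

Let $U_\triangle(y)$ equal $-1$ at $y=0$ and for $y\geqslant3$, equal $1$ at $y=3/2$, and be linear in between. Given $L_0$ and $\varepsilon_1$, let $\mathcal K^\pm$ be the set of real functions $U$ on $[0,\infty)$ that are constant for $y\geqslant5$ and satisfy
$$
|U|\leqslant2,\qquad |U'|\leqslant L_0,\qquad \|U\mp U_\triangle\|_{L_1(0,6)}\leqslant\varepsilon_1 .
$$
We write the Rayleigh equation with wave number $m\in\mathbb Z\setminus\{0\}$ as
\begin{equation}
\Psi_y+imS^{-2}P=G_1,\qquad P_y-imS^2\Psi=G_2,\qquad \Psi|_{y=0}=0 .\label{Ray}
\end{equation}
Here $S=1+imU\partial_t^{-1}$, with integration from $t=-\infty$. On functions proportional to $e^{-imct}$ we have $S=1-U/c$.

\begin{lemma}\label{ray}
There are an absolute constant $\varepsilon_1>0$ and a constant $C=C(L_0)$ such that every $U\in\mathcal K^\pm$ has the following properties.

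1) For some $c$ with $|c\pm0.3-0.2i|\leqslant0.01$, the homogeneous system with $m=1$, $S=1-U/c$ has a solution with $P_*(0)=1$ and $|\Psi_*|+|P_*|\leqslant Ce^{-y}$.

2) There is $\nu\in[\frac1{20},\frac1{10}]$ such that, for all $m\ne0$ and $\mu\in[0,\frac12]$, the problem \eqref{Ray} on $\mathbb R\times(0,\infty)$ is uniquely solvable in the norm $\sup e^{\mu y-|m|\nu t}|\cdot|$, and $|m|\,\|(\Psi,P)\|\leqslant C\|G\|$.
\end{lemma}

\pf Let $m>0$; negative $m$ follow by conjugation. Let $\Delta_m(c,U)$ be the value $\Psi(0)$ for the homogeneous solution with $\Psi=e^{-my}$ on $y\geqslant5$. It is holomorphic in $\im c>0$, and it depends continuously on $U$ in $L_1(0,6)$, locally uniformly in $c$.

1) The function $\phi=(U-c)\Psi$ satisfies $\phi''-\phi=U''\Psi$. For $U_\triangle$ we argue as Rayleigh \cite{Ra} did. Put $y_1=3/2$, $y_2=3$ and $G_{ij}=\frac12(e^{-|y_i-y_j|}-e^{-y_i-y_j})$. Since $U_\triangle''=-\frac83\delta_{y_1}+\frac43\delta_{y_2}$, the nonreal eigenvalues $c$ are those of
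$$
\begin{pmatrix}1-\frac83G_{11}&\frac43G_{12}\\[2pt]-\frac83G_{12}&-1+\frac43G_{22}\end{pmatrix}
\approx\begin{pmatrix}-0.2670&0.1413\\-0.2827&-0.3350\end{pmatrix}.
$$
They equal $-0.301\pm0.197i$ to three decimals. Changing the sign of $U$ changes $c$ to $-\bar c$. Rouch\'e's theorem gives the claim for small $\varepsilon_1$. We have $P_*(0)\ne0$ by uniqueness for the Cauchy problem.

2) First let $S=1-U/c$. The functions $A_\pm=S\Psi\pm iS^{-1}P$ satisfy
$$
A_\pm'\pm mA_\pm=\frac{U'}{U-c}A_\mp+SG_1\pm iS^{-1}G_2,\qquad A_+(0)=-A_-(0).
$$
We integrate $A_-$ from infinity and $A_+$ from zero. If $m\operatorname{dist}(c,[-2,2])\geqslant C L_0$, this is a contraction, with solution operator of norm $O(1/m)$. So the functions $\Delta_m$ have, all together, finitely many zeros in $\im c\geqslant1/40$. Choose $\nu$ different from their imaginary parts. The solution operator $\mathcal G_m(c)$ is then holomorphic, of norm at most $C/m$, in a neighbourhood of $\{\im c=\nu\}\cup\{\infty\}$ that does not depend on $m$. The constants are uniform in $U$, because $\mathcal K^\pm$ is compact in the maximum norm.

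By Cauchy's formula, $\mathcal G_m(c)=\mathcal G_m(\infty)+\frac1{2\pi i}\oint\mathcal G_m(c')(c-c')^{-1}dc'$, over a bounded contour that avoids the line $\im c'=\nu$. We substitute $\frac im\partial_t$ for $c$. In our norm $(\frac im\partial_t-c')^{-1}$ is bounded by $|\im c'-\nu|^{-1}$. The holomorphic functional calculus gives a two-sided inverse of \eqref{Ray} with the stated bound. \qq

\subsection{Parameters, norms and the inductive step}

\textbf{Constants.} We choose, in this order, an absolute constant $K_*$, a small $\varepsilon$ and $L_0=L_0(\varepsilon)$, a small $\eta$, a large even $k$, a large $M$, and a large $n_0$. The steps are numbered by $n\geqslant n_0$.

The constants $C,c_0>0$ and those in $O(\cdot)$ may depend on $K_*$ and $\varepsilon$. They \underline{do not depend on $\eta,k,M$}. The constants $C_*,c_*>0$ and those in $\asymp$ may depend on $\eta,k,M$. No constant depends on $n$ or $n_0$. By $o(1)$ we denote quantities that tend to zero as $n_0\to\infty$, uniformly in $n$.

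Step $n$ has a velocity scale $W_n$ and a time scale $T_n$. We put
\begin{gather*}
\Lambda_n=n^{20},\qquad N_n=n^{21},\qquad \ell_n=n^{200},\qquad \tau_n=e^{-n^5},\\
H_n=W_nT_n,\qquad R_n=T_{n-1}/T_n,\qquad s_n=T_n/\ell_n,
\end{gather*}
and we omit the index $n$ when possible. The scales are defined in section \ref{S5}. They satisfy
\begin{equation}
\begin{gathered}
1/H_n\in\mathbb N,\qquad 1+c_0\eta\leqslant\frac{W_n}{W_{n-1}}\leqslant1+C\eta,\qquad T_{n+k}=\frac{T_n}{\varepsilon\eta W_n},\\
\log W_n\asymp\log R_n\asymp n,\qquad \log(1/T_n)\asymp\log(1/H_n)\asymp n^2 .
\end{gathered}\label{scales}
\end{equation}

\textbf{Regularity in time.} To any norm $\|\cdot\|$ we attach the Gevrey norm
$$
\|f\|_\tau=\|f\|+[f]_\tau,\qquad [f]_\tau=\sum_{i\geqslant1}\frac{\|(\tau\partial_t)^if\|}{(i!)^2}.
$$
Here $\partial_t$ is taken at fixed $\sigma$ and in the original unit of time. All cut-off functions and mollifiers below are of Gevrey class 2.

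Product estimates, and bounds for operators commuting with $\partial_t$, pass to these norms with the same constants. Suppose a linear problem has side conditions invariant under $\partial_t$, and its operator $\mathcal A$ has an inverse bounded by $K$. Differentiating the equation shows that the inverse is bounded by $2K$ in the Gevrey norms, provided $K[\mathcal A]_\tau\leqslant1/2$. In $[\mathcal A]_\tau$ the derivatives act on the coefficients. The next lemma makes this condition automatic.

\begin{lemma}\label{gev}
Let $\tau\leqslant T$, $\sup|f|\leqslant e^{n^3}$ and $\|f\|_\tau\leqslant e^{n^6}$, for the maximum norm. Then $[f]_{\tau'}\leqslant e^{-n^4/2}$ for $\tau'=e^{-n^4}\tau$, on the time interval shortened by $\tau$ at its left end.
\end{lemma}

\pf Let $I=n^6$. On $[t-\tau/(eI),t]$ the Taylor polynomial of $f$ at $t$ of degree $I-1$ differs from $f$ by at most $1$. Markov's inequality gives $|\partial_t^if(t)|\leqslant2e^{n^3}(2eI^3/\tau)^i$ for $i<I$. The terms with $i\geqslant I$ contribute at most $e^{n^6-n^4I}$. \qq

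In each step we use this lemma three times and divide $\tau$ by some constants. This is allowed, since $\tau_{n+1}\leqslant e^{-5n^4}\tau_n$.

\begin{definition}\label{adm}
A flow on $[-T_*,2\Lambda T]$ is \underline{$n$-admissible} if the following holds.

(A) For $|t|\leqslant2\Lambda T$ it is holomorphic in $|\im x|<H_{n-1}/100$, and there
\begin{gather*}
M^{-1}\leqslant|J|\leqslant M,\qquad |h_x|\leqslant\tfrac1{100},\qquad |u|+|v|\leqslant MW,\\
|\dd u|+|\dd v|\leqslant\frac{MW}{T_{n-1}},\qquad |\omega|\leqslant\frac{MW}{|s|+T_{n-1}} .
\end{gather*}
At $\sigma=0$ we have $|u|+|v|\leqslant\eta$. The functions $h,J,u,v,\dd u,\dd v$ have maximum norms $\|\cdot\|_{\tau_n}\leqslant e^{n^6}$.

(B) At $t=x=0$ we have $|u|\leqslant\frac32W$ for $s\leqslant s_{n-k}$. The \underline{profile}, which is $u/W$ as a function of $y=(h(s)-h(s_{n-k}))/H$, differs on $[0,3\ell]$ by at most $\eta$ from some $U_*\in\mathcal K^\pm$, where $\pm=(-1)^n$. The function $U_*$ has Gevrey bounds depending only on $\eta$ and $L_0$.
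\end{definition}

\begin{teo}\label{step}
Let an $n$-admissible flow be given. Let $c$ be the eigenvalue of $U_*$ from Lemma \ref{ray}, and let $B\in\mathbb C$, $|B|\leqslant K_*\eta$. Then there is a flow on $[-T_*,T]$, marked by a tilde, that equals the given one for $t\leqslant-\Lambda T$ and has the following properties.

1) The derivatives of order $l\geqslant0$ in $(t,x)$ of $\tilde u-u$, $\tilde v-v$ at $\sigma=0$, and of $\tilde v-v$ at $\sigma=L$, are bounded by $C_le^{2ln^5-c_*\Lambda}$ for $|\im x|<H/100$.

2) For $-\Lambda T\leqslant t\leqslant T$ the new flow is holomorphic in $|\im x|<H/100$ and has the Gevrey bound of (A) with index $n+1$. In this set
\begin{gather*}
|\tilde u-u|+|\tilde v-v|+T|\dd(\tilde u-u)|+T|\dd(\tilde v-v)|\leqslant C\eta W,\qquad
|\tilde\omega|\leqslant\frac{(M+C\eta)W}{|s|+T},\\
|\tilde J/J-1|\leqslant C\eta\min\{\sigma/T,\,1,\,MH/\sigma\}+\ell^{-1/4},\\
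|\tilde h_x-h_x|\leqslant C\eta\min\{M\sigma/H,\,1,\,MH/\sigma\}+\ell^{-1/4}.
\end{gather*}

3) Let $t=x=0$, and measure $u,\tilde u$ in units of $W$. There is a function
\begin{equation}
F(u)=u-\re\frac{cB}{u-c}+O(\eta^2)\qquad\text{in }C^2([-2,2])\label{F}
\end{equation}
such that, for $s_{n-1}\leqslant s\leqslant s_{n-k}$,
\begin{equation}
\tilde u=F(u)+o(1),\qquad \tilde J/J=F'(u)+O(\eta^2),\qquad |\tilde\omega-\omega|\leqslant e^{-c_*n}W/s .\label{old}
\end{equation}
For $0\leqslant s\leqslant s_{n-1}$ and $\theta=s/T$,
\begin{equation}
\begin{gathered}
\tilde u=\re\big(B-Be^{ic\theta}\big)+O(\eta^2),\qquad \tilde J=1+O(\eta),\\
T\tilde\omega/W=\re\big(icBe^{ic\theta}\big)+O(\eta^2).
\end{gathered}\label{new}
\end{equation}
\end{teo}

The next two sections prove this theorem.

\section{Construction of approximate solutions}\label{S3}

\subsection{Two-scale formulation}

In sections \ref{S3} and \ref{S4} we measure $t$ in units of $T$, the variables $x,\sigma,s,h$ in units of $H$, and velocities in units of $W$. Thus $\dd=\partial_t+W^{-1}\partial_\sigma$ and $s=\sigma-t/W$. The constant $1$ in \eqref{C} and \eqref{P} becomes $1/W$, both $\kappa$ and $\beta'$ become $O(H)$, and the outlet is at $\bar L=L/H$. The label $s_{n-k}$ becomes a number $s_*\asymp1/\ell$.

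The given flow is marked by a bar. By (A), \eqref{P} and Cauchy's estimate,
\begin{equation}
|\partial_xf|+|\dd f|\leqslant C_*/R\qquad\text{for } f=\bar u,\bar v,\bar J,\bar h_x,\quad |t|\leqslant2\Lambda,\quad|\im x|\leqslant\ell .\label{slow}
\end{equation}
In particular $|\bar h_x|\leqslant C_*\sigma/R$. We apply Lemma \ref{gev} to the given flow.

We now choose reference coefficients depending only on the label. Let $j(s)$ and $U^0(s)$ be $\bar J$ and $\bar u$ at $(t,x)=(2,0)$, extended by constants and mollified at the original length $\tau$. The mollification changes them by at most $e^{-n^3}$, since $\partial_\sigma=\dd-\partial_t$ in the original units. Let $\chi(s)$ increase from $0$ for $s\leqslant2s_*$ to $1$ for $s\geqslant3s_*$, and put
$$
\y(s)=\int_{-\infty}^s\chi j\,ds,\qquad d=\y(s)+|\re x|/\ell\qquad(|\re x|\leqslant\pi/H).
$$
Let $U(s)$ equal $U^0$ for $s\leqslant s_*$ and $U_*(\y(s))$ for $s\geqslant2s_*$, and be a convex combination of the two in between. By (B) and \eqref{slow}, we have $|U|\leqslant2$ and
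\begin{equation}
|\bar u-U|+|\bar J/j-1|+|\bar h_x|+|\bar g-1|+|\beta-1|\leqslant C\eta\qquad\text{where } d\leqslant\ell .\label{frozen}
\end{equation}
We apply Lemma \ref{gev} a second time, to the reference coefficients. \textit{All norms in this section are the Gevrey versions of the norms written.} Time derivatives of coefficients then contribute at most $e^{-n^3}$ to any operator norm.

The increments, marked by a hat, are defined for $t\leqslant2$ and vanish for $t\leqslant-\Lambda$. Let $\dd^{-1}$ be integration in time at fixed label, starting from $t=-\Lambda$ or from the moment of entry. The unknown is $V=(\Psi,\alpha,P)$, and we set
\begin{equation}
\begin{gathered}
\hat\psi=\dd^{-1}\Psi,\qquad \hat u=\dd^{-1}\alpha,\qquad \hat p=P,\qquad \hat h=-\dd^{-1}(\beta\hat\psi_x),\qquad v=uh_x-\psi_x,\\
\hat\psi_\sigma=\dd^{-1}\Psi_\sigma,\qquad \hat J=-\dd^{-1}(\beta\,\partial_x\hat\psi_\sigma+\beta'\hat\psi_x).
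\end{gathered}\label{incr}
\end{equation}
The second line is taken as a definition. It gives the true derivatives when $\Psi=0$ at $\sigma=0$, which will hold for the final sum. The increments of $h,J,u,v$ vanish at $\sigma=0$. The first two equations of \eqref{P} hold identically, and it remains to make
$$
\mathcal E(V):=\big(\dd(\psi_\sigma-Ju),\ E_2,\ E_3\big)
$$
small. We look for $V=V^{in}+V^{out}$, where
$$
V^{in}=\sum_{|m|\leqslant N}V_m(t,X,\sigma)e^{im\vartheta},\qquad V^{out}=V^{out}(t,X,\sigma).
$$
Here $\partial_x=\partial_X+\partial_\vartheta$, the given flow depends on $X$, and in the end $X=\vartheta=x$. Both parts are real for real $X,\vartheta$.

Take $\nu$ from Lemma \ref{ray}, $\mu\in[\frac14,\frac12]$ and $\langle m\rangle=\max\{|m|,1\}$. For functions holomorphic in $|\im X|<\mu\ell$, and $i=0,1$, put
\begin{gather*}
|f|_{\mu,i}=\sum_m\langle m\rangle^{-i}\sup e^{\langle m\rangle\nu(3-t)+\mu d}|f_m|,\\
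|f|_\mu^{out}=\sup_{t,\,\im X}e^{\nu(3-t)}\Big(\|f\|_{L_\infty}+\ell^{-1/2}\sup_\sigma\|f\|_{L_2(dX)}+\ell^{-1}\|f\|_{L_2(dXd\sigma)}\Big).
\end{gather*}
The norms of the unknowns and of the right-hand sides $f=(f_1,f_2,f_3)$ are
\begin{gather*}
\|V^{in}\|_\mu=|(\Psi,P)|_{\mu,0}+|(\alpha,\Psi_\sigma/j,P_\sigma/j)|_{\mu,1},\qquad
\|f^{in}\|_\mu=|(f_1/j,f_2,f_3/j)|_{\mu,1},\\
\|V^{out}\|_\mu=|(\nabla\Psi,\alpha,\nabla P)|^{out}_\mu,\qquad \|f^{out}\|_\mu=|f|_\mu^{out},\\
\|V\|_\mu=\|V^{in}\|_\mu+\ell^{1/2}\|V^{out}\|_\mu .
\end{gather*}
We fix $\delta=1/(20N)$. Passing from $\mu$ to $\mu-\delta$, a derivative $\partial_X$ gives the small factor $C/(\delta\ell)$. Restriction to $d\geqslant\ell$ gives the factor $e^{-\delta\ell}$ in the inner norms.

Put $\varrho(t)=\nu(3-t)/2$. A function is called \textit{negligible} if, after setting $X=\vartheta=x$, its Gevrey maximum norm on $\{t\leqslant1,\ |\im x|<\varrho(t)\}$ is at most $e^{-c_*\Lambda}$. The errors in this section have this bound even in $|\im x|<\frac32\varrho(t)$. So their first derivatives in $t$ and $x$ are also negligible, after halving $\tau$.

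\subsection{The linear problems}

With $S=1+imU\dd^{-1}$ and $A_0=(\bar h_x\alpha-\Psi_X)/\bar g$, the principal parts of $\mathcal E$ are
\begin{align*}
(L^{in}V)_m&=\big(S\Psi_\sigma-j\alpha,\ \ S\alpha+imP,\ \ P_\sigma-imjS^2\Psi\big)_m,\\
L^{out}V&=\big(\Psi_\sigma-\bar J\alpha,\ \ \bar g\alpha+\bar h_xA_0+P_X,\ \ \bar JA_0+P_\sigma\big).
\end{align*}

\begin{lemma}\label{inner}
There is a linear operator $\mathcal R$, acting on functions $f$ with harmonics $|m|\leqslant N$, such that $\|\mathcal Rf\|_\mu\leqslant C\|f\|_\mu$ and $L^{in}\mathcal Rf-f$ is negligible when $\|f\|_\mu\leqslant1$. For $m\ne0$ we have $\Psi_m=0$ at $\sigma=0$. If $f$ is supported in $s\leqslant3s_*$, then $|(\Psi,P)|_{\mu,0}\leqslant o(1)\|f\|_\mu$.
\end{lemma}

\pf The variable $X$ is a parameter. For $m=0$ we put $\alpha=f_2$ and integrate the other two equations from $\sigma=\bar L$.

Let $m\ne0$. Since $U$ is real, both $S$ and $S^{-1}=1-imU(\dd+imU)^{-1}$ are bounded by $C$. Eliminating $\alpha=S^{-1}(f_2-imP)$, we get
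\begin{equation}
\Psi_\sigma+imjS^{-2}P=G_1:=S^{-1}f_1+jS^{-2}f_2,\qquad P_\sigma-imjS^2\Psi=G_2:=f_3 .\label{red}
\end{equation}
Cut $G$ off in $1\leqslant t\leqslant2$ and extend it by zero to the whole $(t,s)$-plane. Consider the \textit{auxiliary problem}: the system \eqref{red} in this plane, with $\chi j$ in place of $j$, with integration from $t=-\infty$ in $S$, and with $\Psi=0$ for $s\leqslant-s_*$. Subtract from $(\Psi,P)$ the function $e^{-\y}\int_{-\infty}^s\mathbf 1_{s\leqslant3s_*}G\,ds$. What is left is a function of $(t,\y)$ solving \eqref{Ray} for $U_*$. By Lemma \ref{ray} the auxiliary problem is uniquely solvable, and
\begin{equation}
|m|\,\|(\Psi,P)\|\leqslant C\|\mathbf 1_{s>3s_*}G/j\|+C_*Ns_*\|G/j\|,\qquad Ns_*=o(1).\label{thin}
\end{equation}
For $-\Lambda\leqslant t\leqslant2$ the inlet lies in $|s|<s_*$, where $\chi=0$. As $G=0$ for $\sigma<0$, we have $\Psi=0$ at $\sigma=0$.

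Multiply the solution by a cut-off $\chi_0(t)$ that vanishes for $t\leqslant-\Lambda$ and equals $1$ for $t\geqslant1-\Lambda$. Where $\chi_0\neq1$, the weight makes all functions very small. The errors due to $\chi_0$ are therefore at most $C_*Ne^{-|m|\nu\Lambda}$ at all times, and they are negligible. Apart from them, for $t\leqslant1$ we have solved \eqref{red} with the right-hand side $G+\mathcal SG$, where
$$
\mathcal SG=im(1-\chi)j\,(S^{-2}P,\,-S^2\Psi).
$$
This function is supported in $s\leqslant3s_*$. By \eqref{thin}, $\|\mathcal S\|\leqslant C$ and $\|\mathcal S^2\|=o(1)$. It remains to apply the construction to $(1+\mathcal S)^{-1}G$. The $\sigma$-derivatives are estimated from the equations, and the last assertion follows from \eqref{thin}. \qq

\begin{lemma}\label{outer}
The problem
$$
L^{out}V=f,\qquad \Psi=\gamma_0\ \text{ at }\sigma=0,\qquad (\Psi-\gamma_1)_X=0\ \text{ at }\sigma=\bar L
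$$
has a solution, linear in the data, with
$$
\|V\|_{\mu-\delta}\leqslant C_*\delta^{-1}\big(\|f\|_\mu+(\delta\ell)^{-1}\|(\gamma_0,\gamma_1)\|_\mu\big).
$$
The norm of $\gamma_0,\gamma_1$ consists of the first two terms of $|\cdot|^{out}_\mu$.
\end{lemma}

\pf Extend $\gamma_0,\gamma_1$ with cut-off functions of width $\ell$ in $\sigma$. This reduces the problem to $\gamma_0=\gamma_1=0$. Fix $t$ and $\im X$, and put $\alpha=(\Psi_\sigma-f_1)/\bar J$. A periodic $P$ exists if and only if
$$
\int\big((\bar g\alpha+\bar h_xA_0)\varphi_\sigma-\bar JA_0\varphi_X\big)=\int(f_2\varphi_\sigma-f_3\varphi_X)
$$
for all $\varphi$ that vanish at $\sigma=0$ and are constant at $\sigma=\bar L$. For real $X$, $f_1=0$ and $\varphi=\Psi$, the left side equals $\int\bar g\bar J(\alpha^2+A_0^2)$. By \eqref{slow} the form stays coercive for $|\im X|\leqslant\ell$. The Lax--Milgram lemma gives a solution, holomorphic in $X$, with $\|(\nabla\Psi,\alpha,\nabla P)\|_{L_2}\leqslant C_*\|f\|_{L_2}$. This bound passes to the Gevrey norms.

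In a narrower strip, the gradients of $\Psi_X$ and $P_X$ are bounded in $L_2$ with the extra factor $C/(\delta\ell)$. The one-dimensional Sobolev inequality, first in $\sigma$ and then in $X$, bounds the other two norms of $\Psi_X$ and $P_X$. Finally, the equations express $\alpha,\Psi_\sigma,P_\sigma$ algebraically through $\Psi_X,P_X,f$. \qq

\subsection{The iteration}

Define
$$
\mathcal N^{out}=L^{out}V^{out}-\mathcal E(V^{out}),\qquad
\mathcal N^{in}=L^{in}V^{in}-\mathcal E(V^{in}+V^{out})+\mathcal E(V^{out}).
$$
Both vanish at $V=0$.

\begin{lemma}\label{nonlin}
On a ball $\|V\|_\mu\leqslant C\eta$, and with values measured at $\mu-\delta$, the map $V\mapsto\mathcal N^{in}$ has Lipschitz constant $O(\eta)$. The map $V^{out}\mapsto\mathcal N^{out}$ has Lipschitz constant at most $C_*/(\delta\ell)$.
\end{lemma}

\pf The operator $\dd^{-1}$ gains the factor $(\nu\langle m\rangle)^{-1}$. Since $\langle m_1+m_2\rangle\leqslant\langle m_1\rangle+\langle m_2\rangle$ and $3-t\geqslant1$, we have $|f_1f_2|_{\mu,i}\leqslant C|f_1|_{\mu,i}|f_2|_{\mu,0}$. Indeed, when $\langle m_1\rangle>\langle m_1+m_2\rangle$, the ratio of these numbers is absorbed by the exponential weight. By \eqref{incr}, the norm of $V$ controls the inner parts of $\hat h,\hat h_x,\hat J/j,\hat u,\hat v$ in $|\cdot|_{\mu-\delta/2,0}$. It controls their derivatives $\dd$ and $\partial_x$ in $|\cdot|_{\mu-\delta/2,1}$.

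Expand $\mathcal E$, using the geometric series for $1/g$. Each term contains at most one factor that needs the norm with index $1$. Each term of the first and third components contains exactly one of the factors $J,\dd J,\Psi_\sigma,P_\sigma$, which are measured relative to $j$. The only exception is $\beta'Q$, which has the factor $H$.

Keep the terms linear in $V^{in}$. In them drop $\partial_X$, the terms with a factor $H$ and the derivatives \eqref{slow}, and replace $(\bar u,\bar J,\bar h_x,\bar g,\beta)$ by $(U,j,0,1,1)$. Then $\dd\hat J=-im\dd^{-1}\Psi_\sigma$ and $\hat v=-imS\hat\psi$, and the result is $L^{in}V^{in}$. So, where $d\leqslant\ell$, every term of $\mathcal N^{in}$ has one inner factor and at least one of the following:
\begin{itemize}
\item a second inner factor, or one of the differences \eqref{frozen}; these give $O(\eta)$;
\item a factor $C_*\ell^{-1/2}$ from $V^{out}$, a factor $C_*/(\delta\ell)$ from $\partial_X$, or a factor $C_*(H+1/R)$; these give $o(1)$.
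\end{itemize}
Where $d\geqslant\ell$, the coefficients are bounded by $C_*$, and we gain $e^{-\delta\ell/2}$. Thus the constant in $O(\eta)$ does not depend on $k$ and $M$.

For the outer part, $\hat J$, $\hat h_x$ and their $\dd$-derivatives contain a derivative $\partial_X$ of $\nabla\Psi$, or the factor $\beta'$. Hence every term of $\mathcal N^{out}$ contains an extra $\partial_X$, a factor $H$, or one of the derivatives \eqref{slow}. In products we bound all factors but one in $L_\infty$. \qq

We now introduce the wave. With the eigenfunction of Lemma \ref{ray}, take
$$
(\Psi,P)=\chi_0(t)\exp\Big(-\frac{1-\cos HX}{(H\ell)^2}\Big)\re\Big(cB\,e^{i(\vartheta-ct)}(\Psi_*,P_*)(\y)\Big),
$$
and $\alpha_m=-imS^{-1}P_m$. Its norm is $O(\eta)$, because $\im c>\nu$. Without $\chi_0$ it solves the homogeneous auxiliary problem. So $L^{in}$ maps it, up to negligible errors, to a function $f^0$ of norm $O(\eta)$ supported in $s\leqslant3s_*$. We subtract $\mathcal Rf^0$ and call the result $V^0$. Then $L^{in}V^0$ is negligible, and $(\Psi,P)$ has changed by $o(1)$.

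Let $\Pi$ be the projection on $|m|\leqslant N$. Starting from zero, we iterate the map $V\mapsto V_+$ given by
\begin{gather*}
V_+^{in}=V^0+\mathcal R\,\Pi\,\mathcal N^{in}(V),\qquad L^{out}V_+^{out}=\mathcal N^{out}(V^{out}),\\
\gamma_0=-(\Psi_+^{in})_0\big|_{\sigma=0},\qquad \gamma_1=W^{-1}\dd^{-1}\Psi^{out}_\sigma\big|_{\sigma=\bar L}.
\end{gather*}
We have $\delta^{-2}\ell^{-1/2}=o(1)$. By Lemmas \ref{inner}--\ref{nonlin}, for small $\eta$ the iterates stay in a ball of radius $O(\eta)$. Their successive differences are at least halved, while $\mu$ decreases by $4\delta$ each time. We start with $\mu=1/2$ and stop after $N$ iterations. The result satisfies
$$
\|V\|_{1/4}\leqslant C\eta,\qquad \|V^{in}-V^0\|_{1/4}\leqslant C\eta^2,\qquad \Psi|_{\sigma=0}=0 .
$$
It is smooth in $\sigma$, since the linear equations express $\sigma$-derivatives through the other derivatives.

The residual $\mathcal E(V)$ consists of the errors of Lemma \ref{inner}, the last difference of size $2^{-N}$, and the harmonics $|m|>N$. All of these are negligible. Hence $\psi_\sigma-Ju$, $E_2$ and $E_3$ are negligible.

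Near the outlet $V^{in}$ is negligible because of the weight $e^{\mu d}$. At the outlet, the choice of $\gamma_1$ makes $\hat\psi_{tx}=(\Psi-W^{-1}\hat\psi_\sigma)_x$ negligible. Hence $\hat v$ is negligible there. Averaging $E_2$ in $x$ shows that $\oint\w\,dx$ is negligible at the outlet as well.

Set $X=\vartheta=x$. For $t\leqslant1$ and $|\im x|<\varrho(t)$ we obtain
\begin{equation}
|f|+|f_x|+|\dd f|\leqslant\big(C\eta e^{-\y/5}+\ell^{-1/3}\big)e^{\nu t/2},\qquad f=\hat u,\ \hat v,\ \hat h_x,\ \hat J/\bar J .\label{size}
\end{equation}
The pressure increment $P^b$ at $\sigma=0$ satisfies
\begin{equation}
P^b_x=\partial_x\re\big(cBe^{i(x-ct)}\big)+O(\eta^2e^{\nu t/2})\label{wallp}
\end{equation}
for $-\Lambda\leqslant t\leqslant0$, $|\re x|\leqslant5\Lambda$, $|\im x|<\nu$. Here the real part is continued analytically in $x$.

It remains to define $q$, for which we use the original units. Write $d\Upsilon=q^c\,dx\wedge d\sigma$. By \eqref{Lie}, $\dd q^c+(\beta uq^c)_x=E_{3x}-E_{2\sigma}$. Hence $q:=q^c+E_2$ satisfies
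$$
\dd q+(\beta uq)_x=E_{3x}+E_{2t}+(\beta uE_2)_x ,
$$
whose right side is negligible. By \eqref{forms}, $\{\w,\z\}+q=E_2+i(\psi_\sigma-Ju)_x$ is negligible too. At $\sigma=0$ we have $q^c-\bar q=-\dd\hat u$.

We return to the scaled units. Since $|\im u|\leqslant C\eta$, the backward characteristics of $D$ stay in $|\im x|<\varrho(t)$. Along them $q/J$ is constant up to negligible errors where $\beta=1$, and $q$ is negligible elsewhere. A particle with label $s$ enters at time $-Ws$. So (A) and \eqref{size} give
\begin{equation}
|q/J|\leqslant(M+C\eta)\,q_*(s),\qquad q_*(s):=(|s|+1/W)^{-1}\leqslant1/\sigma .\label{qb}
\end{equation}

Finally we subtract from $\w$ its negligible mean value at the outlet. Writing $\partial_\sigma$ through $\dd$ and $\partial_t$, we see that the Gevrey norm of $q$ is at most $e^{3n^5}$. We apply Lemma \ref{gev} a third time, to $h,h_x,J,u,v,q$. We call the result the \textit{approximate flow}.

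\section{Construction of exact solutions}\label{S4}

The lower layers of the approximate flow have very large vorticity and very fast instabilities. With fixed boundary data we could not control the growth of even a negligible error. We therefore leave the boundary velocity free. This lets us invert the Cauchy--Riemann operator in such a way that a thin layer acts only on the fluid below it.

\subsection{The linearized problem}

We work on an interval $[t_0,t_1]\subset[-\Lambda,1]$ with
$$
\Theta:=t_1-t_0\leqslant100\sqrt\Lambda\,\varrho_0,\qquad \varrho_0:=\varrho(t_1).
$$
For $r\in[\frac12,1]$, let $\|\cdot\|_r$ be the maximum norm on $|\im x|<r\varrho(t)$, with Gevrey parameter $r\tau$. Negligible now refers to these norms, and $\delta\in(0,\frac1{50})$ is a free parameter.

Let $(h,\w,q)$ differ negligibly from the approximate flow, together with the first derivatives of $h$ and $\w$. Let $e=(e_1,e_2,e_3)$ be its residual in \eqref{C}, which we suppose negligible. Then
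\begin{equation}
|\z_x-1|\leqslant\tfrac1{50},\qquad c_*\leqslant|\z_\sigma|\leqslant2M,\qquad |\arg(\z_\sigma/i)|+|\im u|\leqslant C\eta .\label{geo}
\end{equation}
Variations are marked by a dot. The variations $\dot u,\dot v$ are linear combinations of $\dot\w(x)$, $\overline{\dot\w(\bar x)}$ and $\dot h$. Put $\xi=\dot\z/\z_x=i\dot h/(g\z_x)$.

\begin{lemma}\label{lin}
Let $f$ vanish for $t\leqslant t_0$. Let $f_1,f_2$ be real for real $x$, and $f_1=0$ for $Hs\geqslant5/4$. Then the system
\begin{equation}
\begin{gathered}
D\dot h=\beta(\dot v-h_x\dot u)+f_1,\qquad \dd\dot q+(\beta u\dot q+\beta q\dot u)_x=f_2,\\
\{\dot\w,\z\}+\{\w,\dot\z\}+\dot q=f_3+(\xi e_3)_x
\end{gathered}\label{L}
\end{equation}
has a solution that vanishes for $t\leqslant t_0$. It has $\dot h=0$ at $\sigma=0$ and for $Hs\geqslant5/4$, and $\oint\dot\w\,dx=0$ at $\sigma=\bar L$. The solution and its first derivatives are bounded in $\|\cdot\|_{r-4\delta}$ by $\exp(n^{17}\delta^{-3})\|f\|_r$.
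\end{lemma}

\pf \textit{a) A right inverse of $\{\cdot,\z\}$.} Let $Y=\delta\varrho_0/(4M)$, $\z=\z(x,\sigma)$ and $\z'=\z(x',\sigma')$. Define $\mathcal I=\mathcal I_1+\mathcal I_2$ by
\begin{align*}
\mathcal I_1G&=\frac{iH}{4\pi}\int_Y^{\bar L}\int_{x-\pi/H}^{x+\pi/H}\Big(\cot\frac{H(\z-\z')}2+i\Big)G(x',\sigma')\,dx'\,d\sigma',\\
\mathcal I_2G&=-\frac1{2\pi i}\int_{\min\{\sigma,Y\}}^Y\oint_{|x'-x|=4M(\sigma'-\sigma)}\frac{G(x',\sigma')}{\z'-\z}\,dx'\,d\sigma' .
\end{align*}
By \eqref{geo}, in both integrals $|\z-\z'|\geqslant c_*(|x-x'|+|\sigma-\sigma'|)$. The quotient of $\z-\z'$ by this distance has a very small seminorm $[\cdot]_\tau$. So the bounds for the kernels hold for their Gevrey sums too.

For real $x$, $\mathcal I_1$ is the periodic Cauchy transform, so $\{\mathcal I_1G,\z\}=\mathbf 1_{\sigma>Y}G$. This identity continues analytically in $x$. The constant $i$ in the kernel makes the mean value at $\sigma=\bar L$ vanish.

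In $\mathcal I_2$ the circle encloses exactly one zero of $\z'-\z$, by Rouch\'e's theorem. The residue is a holomorphic function of $\z$, and it equals $G/\z_x$ when $\sigma'=\sigma$. Hence $\{\mathcal I_2G,\z\}=\mathbf 1_{\sigma<Y}G$, and $\{\mathcal IG,\z\}=G$.

If we give up a width $\epsilon\leqslant\varrho_0$ of the strip, then
\begin{equation}
|\mathcal I_1G_x|\leqslant C_*\log\frac1{H\epsilon}\,\sup_{\sigma'\geqslant Y}|G|,\qquad
|\mathcal I_2G_x|\leqslant\frac{C}{\epsilon}\int_{\min\{\sigma,Y\}}^Y\sup_{x'}|G|\,d\sigma' .\label{I}
\end{equation}
For the first bound, integrate by parts in $x'$ when $|\sigma-\sigma'|\geqslant\epsilon$, and use Cauchy's estimate otherwise. In the second bound, $|x'-x|\leqslant4M(\sigma'-\sigma)+\epsilon$.

\textit{b) Reduction.} Let $q^0$ solve $\dd q^0+(\beta uq^0)_x=f_2$. This transport equation and those below have zero initial and inflow data. We put
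$$
\dot q=q^0+\phi_x,\qquad D\phi=-\beta q\dot u,\qquad
\dot\w=\xi\w_x+\mathcal I(f_3-q^0)+\mathcal I\,\partial_x(q\xi-\phi).
$$
The identity $\{\xi\w_x,\z\}+\{\w,\xi\z_x\}=(\xi\{\w,\z\})_x$ shows that the last two equations of \eqref{L} hold. Together with the first equation we get a closed system for $Z=(\dot h,\phi)$:
$$
DZ=\mathcal A_1Z+\mathcal A_2Z+\text{known terms}.
$$
Here $\mathcal A_2$ contains $\mathcal I_2$, and $\mathcal A_1$ contains $\mathcal I_1$ and the local terms. We measure $\phi$ and its time derivatives relative to the weight $q_*(s)$, which is constant on characteristics. By \eqref{qb} and \eqref{I}, $\mathcal A_1$ has the bound $C_*Y^{-1}\log(1/(H\epsilon))$. The operator $\mathcal A_2$ is bounded by $C_*/\epsilon$ times an integral over $\sigma<\sigma'<Y$ against $q_*(s')\,ds'$. The total mass of this measure is at most $C_*n^2$.

\textit{c) Summation of the Picard series.} Differentiation of the system in $t$ produces a third operator $\mathcal A_3$, made of the terms $(\partial_t^i u)\beta\partial_x$ with $i\geqslant1$. It has the bound $C/\epsilon$. To estimate the $l$-th term of the series we take $\epsilon=\delta\varrho_0/l$ and use the domains
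$$
|\im x|<(r-3\delta)\varrho(t)+4M\min\{\sigma,Y\}+i\epsilon,\qquad 0\leqslant i\leqslant l .
$$
They are invariant under backward characteristics, since $C\eta+4M/W<\nu/8$. Each of the three operators leads from one domain to the next. The ordered time integrals give $\Theta^l/l!$. Consider a product containing $l_i$ factors $\mathcal A_i$, $i=1,2,3$. There are two further gains.

First, follow the product backward in time. A factor $\mathcal A_2$ at time $t'$ leads to a larger label $s'$, with $s'\leqslant Y-t'/W$. A later factor $\mathcal A_1$, at a time $t''\leqslant t'$, either keeps the label or leads to a label at least $Y-t''/W\geqslant s'$. Transport and $\mathcal A_3$ keep the label. Thus the labels integrated in the factors $\mathcal A_2$ are ordered, and their integral is at most $(C_*n^2)^{l_2}/l_2!$.

Second, suppose that $i$ time derivatives are distributed as $i=i_1+i_2+\cdots$. The Gevrey weight and the Leibniz coefficient leave the factor $i_1!\,i_2!\cdots/i!$. It is at most $1/l_3!$, since at least $l_3$ of the indices are positive.

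There are $3^l$ products, and $l^{l_i}/l_i!\leqslant e^l$. So the $l$-th term has norm at most
$$
\frac{\big(C_*\mathcal B\log(l+2)\big)^l}{l!},\qquad \mathcal B=1+\frac{\Theta n^2}{\delta^2\varrho_0}\leqslant Cn^{12}\delta^{-2},
$$
times the norm of the transported known terms. The sum of the series is at most $\exp(C_*\mathcal B^{4/3})\leqslant\exp(C_*n^{16}\delta^{-3})$. The same argument, without $\mathcal A_2$, bounds $q^0$.

Derivatives in $x$ and $t$ cost at most $e^{3n^5}\delta^{-2}$ each, with a further decrease of $r$. The equations \eqref{L} then give $\dot h_\sigma$, $\dot q_\sigma$ and $\dot\w_\sigma$. \qq

\subsection{Newton's method}

Suppose that the residual $e$ is negligible and vanishes for $t\leqslant t_0$. Apply Lemma \ref{lin} with $f=-e$, add the solution, and repeat. At the $i$-th iteration use $\delta_i=(20(i+1))^{-2}$. The new residual is quadratic, including the term $(\xi e_3)_x$. Its first component contains the factor $\beta$. So the norms $\mathsf e_i$ of the residuals satisfy
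$$
\mathsf e_{i+1}\leqslant\exp(3n^{17}\delta_i^{-3})\,\mathsf e_i^2,\qquad\text{and hence}\qquad
\log\mathsf e_i\leqslant2^i(Cn^{17}-c_*\Lambda).
$$
Since $\Lambda=n^{20}$, the corrections and their first derivatives have a negligible sum. The limit solves \eqref{C}.

We do this first on $[-\Lambda,-\sqrt\Lambda]$, and cut the correction off between $-2\sqrt\Lambda$ and $-\sqrt\Lambda$. The new residual is negligible and vanishes for $t\leqslant-2\sqrt\Lambda$. Then we do it on $[-2\sqrt\Lambda,1]$. In the end $r>1/2$.

The solution is smooth in $\sigma$, because \eqref{C} expresses $h_\sigma,q_\sigma,\w_\sigma$ through derivatives in $t$ and $x$. The transport equation keeps $q=0$ for $Hs\geqslant1/4$. So we have obtained a flow, and it differs negligibly from the approximate one.

This proves part 1) of Theorem \ref{step}. Part 2) follows from \eqref{size} and \eqref{qb}, with three remarks in the original units. The factor $MH/\sigma$ comes from $\y\geqslant\sigma/(2MH)-1$. The factor $\sigma/T$ comes from integrating $\dd\hat J$ from the moment of entry. The factor $M\sigma/H$ comes from $\hat h_x=\int_0^\sigma\hat J_x$.

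\subsection{Action of the wave on the lower layers}

We prove part 3). For $\sigma\leqslant s_*$ we have $|h_x|+|P_x-P_x^b|\leqslant C_*/\ell$. By \eqref{slow} and the smallness of $E_2$, the particles there obey
\begin{equation}
\ddot x=-P_x^b(t,x)+O(\ell^{-1/2}).\label{ode}
\end{equation}
Solve $\ddot x=-P_x^b$ backward from $x(0)=0$, $\dot x(0)=u\in[-3,3]$. By \eqref{wallp} the force and its $x$-derivatives are $O(\eta e^{\nu t/2})$. So $x(t)=ut+O(\eta|t|)$ in $C^2$ with respect to $u$. In the same norm,
$$
\dot x(-\Lambda)=u+\re\int_{-\infty}^0icBe^{i(u-c)t}dt+O(\eta^2)=u+\re\frac{cB}{u-c}+O(\eta^2).
$$
Let $F$ be the inverse of this function. It satisfies \eqref{F}.

By Gronwall's inequality, the error in \eqref{ode} changes velocities by $O(\Lambda\ell^{-1/2})=o(1)$. The labels $s\geqslant s_{n-1}$ entered before the time $-\Lambda$, when the two flows coincide. On $|t|,|x|\leqslant5\Lambda$, at fixed label, $\bar u$ varies by at most $C_*\Lambda/R$ and $\bar\omega$ by at most $C_*\Lambda q_*/R$. As vorticity is transported, we get the first and third relations of \eqref{old}.

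For the second relation let $u_0=\bar u(0,0,s)$. Up to errors $O(\eta^2e^{\nu t/2}+\ell^{-1/2})$ in a strip of fixed width,
$$
(\dd+u_0\partial_x)\hat u=-P_x^b,\qquad (\dd+u_0\partial_x)(\hat J/\bar J)=-\hat u_x .
$$
Two integrations give $\hat J/\bar J=\re\big(cB(u_0-c)^{-2}\big)+O(\eta^2)$ at $t=x=0$, as required.

For labels below $s_{n-1}$, condition (A) and \eqref{slow} give $\bar u=o(1)$ and $\bar J=1+O(\eta)$. Here we use that $J=1+v$ at the inlet, in the original units. In those units also $T\bar\omega/W=o(1)$. Integrating \eqref{ode} from the time $-\min\{\theta,\Lambda\}$ gives the formula for $\tilde u$ in \eqref{new}. The formula for $\tilde\omega$ follows from $q-\bar q=-\dd\hat u$ at entry and from \eqref{wallp}. Theorem \ref{step} is proved. \qq

\section{Blow-up result}\label{S5}

We return to the original units. By $u_n,J_n,\omega_n$ we denote the values of the $n$-th flow at $t=x=0$, as functions of $s$. The \textit{layer born at step $n$} consists of the labels $s_n\leqslant s\leqslant s_{n-1}$. It carries the wave of step $n+k$.

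The first $k$ layers will be placed in the initial data. To describe them we add $k$ \textit{preliminary steps} $n_0-k\leqslant n<n_0$. In these, $c$ is the eigenvalue of $(-1)^nU_\triangle$, and $F$ is given by \eqref{F} without the error term.

\subsection{Choice of the scales and of the amplitudes}

We follow three velocities $\lambda_n^-<\lambda^0_n<\lambda_n^+$, defined by $\lambda_{n+1}=W_nF_n(\lambda_n/W_n)$. At $n=n_0-k$ we take $\lambda^\pm=\pm e^{n_0}$ and $\lambda^0=(-1)^n\eta e^{n_0}$. We put
$$
T_n=e^{-n_0^2-n_0(n-n_0)/k}\quad\text{for }n_0-k-1\leqslant n<n_0,\qquad T_{n+k}=\frac{T_n}{\varepsilon\eta W_n}\quad\text{for }n\geqslant n_0-k .
$$
Here $W_n$ is the number nearest to $(\lambda_n^+-\lambda_n^-)/2$ for which $1/(W_nT_n)$ is an integer. Within step $n$ we measure velocities in units of $W_n$. We shall maintain
\begin{equation}
\lambda^\pm=\pm1+O(\eta),\qquad \lambda^0=(-1)^n\eta+O(\eta^2).\label{lam}
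\end{equation}

Let $K_0$ be a large absolute constant, $K_*=10^6K_0$, and
$$
\zeta_n=\log\frac{\lambda^+-\lambda^0}{\lambda^0-\lambda^-},\qquad
K=\begin{cases}1000K_0,&\text{if }(-1)^n\zeta_n>0,\\ K_0,&\text{otherwise.}\end{cases}
$$
We choose $B$ with
$$
\re B=-(-1)^n\eta-\lambda^0,\qquad K\eta\leqslant\im B\leqslant200K\eta,
$$
in such a way that the damped oscillation
$$
\Phi_n(\theta):=-(-1)^n\eta^{-1}\re\big(Be^{ic\theta}\big)
$$
has, at some $\theta>0$, a local maximum equal to $1+\frac89\varepsilon^2|c|^{-2}$.

Such a choice exists. Consecutive maxima have the ratio $\exp(2\pi\im c/|\re c|)\in(40,100)$. As $\im B$ runs through its interval, the argument of $B$ hardly changes, so each maximum increases continuously by a factor larger than $100$. One of them therefore passes through the prescribed value. It lies at a positive $\theta$, because $K_0$ is large.

We have $\Phi_n(0)=2+O(\eta)$ and $\Phi_n''+2\im c\,\Phi_n'+|c|^2\Phi_n=0$. This gives the following picture, with absolute constants, for small $\varepsilon$.

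\begin{description}
\item[(Z)] The set $I=\{\theta\geqslant0:\ |\Phi_n-1|\leqslant\varepsilon^3\}$ lies in a fixed compact subset of $(0,\infty)$. It consists of a bounded number of intervals, and $\Phi_n$ crosses the level $1$ in each of them. On the last two, $\Phi_n'/\varepsilon$ equals $\frac43$ and $-\frac43$ respectively, up to an absolute multiple of $\varepsilon$. On the others, $|\Phi_n'|$ is bounded from below. After the last interval $\Phi_n<1$.
\end{description}

Write $F(u)-F(\lambda^0)=(1+\gamma(u))(u-\lambda^0)$.

\begin{lemma}\label{amp}
The relations \eqref{scales} and \eqref{lam} hold at all steps. Moreover, for $u$ between $\lambda^0$ and $\lambda^\pm$,
\begin{equation}
c_0\eta\leqslant\gamma(u)\leqslant C\eta,\qquad \gamma(u)-\gamma(\lambda^\pm)\geqslant c_0\eta\,|u-\lambda^\pm| .\label{gam}
\end{equation}
\end{lemma}

\pf In the inductive step we use only $|\lambda^\pm\mp1|\leqslant0.01$ and $|\lambda^0|\leqslant2\eta$, so the constants do not accumulate. By \eqref{F},
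$$
F(\lambda^0)=\lambda^0+\re B+O(\eta^2)=-(-1)^n\eta+O(\eta^2),
$$
and in $C^1$
$$
\gamma(u)=-\re\frac B{u-c}+O(\eta^2)=\im B\,\frac{\im c}{|u-c|^2}-\re B\,\re\frac1{u-c}+O(\eta^2).
$$
Since $|\re B|\leqslant3\eta$, the first term on the right dominates for large $K_0$. We have
$$
|\lambda^\pm-c|^2-|u-c|^2=(\lambda^\pm-u)(\lambda^\pm+u-2\re c)\geqslant0.3\,|\lambda^\pm-u|,
$$
because $|\re c|\leqslant0.31$. This proves \eqref{gam}, and with it the bounds for $W_{n+1}/W_n$.

The function $\im c/|u-c|^2$ is about $0.38$ at the one of $\lambda^\pm$ nearer to $c$, and about $0.12$ at the other. Hence
$$
0.1\im B\leqslant-(-1)^n(\zeta_{n+1}-\zeta_n)\leqslant0.4\im B .
$$
A step with $K=K_0$ moves $\zeta$ away from zero by at most $80K_0\eta$. It is followed by a step in the opposite direction, of length between $100K_0\eta$ and $C\eta$. So $\zeta_n=O(\eta)$, which gives \eqref{lam}.

Finally, $\log R_n\asymp n_0$ for $n_0-k<n\leqslant n_0$, and $R_{n+k}=R_nW_n/W_{n-1}$. The remaining relations of \eqref{scales} follow. \qq

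\subsection{The shape of a layer after $k$ steps}

\begin{lemma}\label{shape}
The constants $\varepsilon,L_0,\eta,k$ can be chosen, independently of $M$, so that the following holds for large $n_0$. Suppose that the $n$-th flow satisfies (A). Suppose also that each step $l=n-k,\dots,n-1$ obeys \eqref{new} on $[s_l,s_{l-1}]$, obeys \eqref{old} on $[s_{l-1},s_{n-k-1}]$ if $l>n-k$, and gives $|u_{l+1}|\leqslant C\eta W_l$ for $s\leqslant s_l$. Then the $n$-th flow satisfies (B).
\end{lemma}

\pf A layer is born with velocities between $\lambda^-$ and $\lambda^+$, and the maps $F$ are increasing. Over $k$ steps the errors in the first relation of \eqref{old} remain $o(1)$. Hence $|u_n|\leqslant\frac32W_n$ for $s\leqslant s_{n-k-1}$.

Let $i=n-k$, and consider the layer born at step $i$, with $\theta=s/T_i$. By \eqref{new},
\begin{equation}
\frac{u_{i+1}-\lambda^0_{i+1}}{\eta W_i}=(-1)^i(\Phi_i-1)+O(\eta),\qquad
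-\frac{T_i\,\omega_{i+1}}{\eta W_i}=(-1)^i\Phi_i'+O(\eta).\label{birth}
\end{equation}
Denote by $\mathcal U(y)$ the profile in (B). Since $J\geqslant1/M$, the heights $y\leqslant3\ell$ belong to this layer. The third equation of \eqref{C} and the bound \eqref{slow} give $\mathcal U'=-T_n\omega_n+o(1)$ there. By \eqref{old} the vorticity has not changed since birth, up to $o(W_i/T_i)$. The definition of $T_n$ yields
\begin{equation}
\mathcal U'=(-1)^n\varepsilon^{-1}\Phi_i'(\theta)+O(\eta).\label{slope}
\end{equation}
So $|\mathcal U'|\leqslant L_0$, where $L_0$ is an absolute constant divided by $\varepsilon$.

Let $\theta\notin I$. Follow the exact orbit $u$ of $u_{i+1}(s)$ under the maps $F$. Put $\rho=(u-\lambda^0)/(\lambda^\pm-\lambda^0)$, with the sign for which $\rho>0$. By \eqref{birth}, initially $\rho\geqslant\varepsilon^3\eta/4$. By \eqref{gam}, each step replaces $\rho$ by a number between $\rho+c_0\eta\rho(1-\rho)$ and $1$. So $1-\rho\leqslant\eta^2$ after a number $k_0(\varepsilon,\eta)$ of steps.

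At every later step, \eqref{old} and \eqref{gam} show that $J$ is multiplied by
$$
1+\gamma(\lambda^\pm)+(\lambda^\pm-\lambda^0)\gamma'(\lambda^\pm)+O(\eta^2)\leqslant(1+\gamma(\lambda^\pm))(1-c_0\eta).
$$
The product of the factors $1+\gamma(\lambda^\pm)$ is the growth factor of $\lambda^\pm-\lambda^0$, which is at most $2W_n/W_i$. We now fix $k=k(\varepsilon,\eta)$ so large that
\begin{equation}
\mathcal U=\lambda_n^\pm/W_n+O(\eta^2),\qquad J_n\leqslant W_n/W_i\qquad\text{for }\theta\notin I .\label{flat}
\end{equation}
The sign here is that of $(-1)^n(\Phi_i-1)$.

We can now read off the profile from (Z). Since $H_n=T_iW_n/(\varepsilon\eta W_i)$, the labels outside $I$ and below its last interval occupy a total height $O(\eta)$ in the variable $y$. Across each interval of $I$, the profile passes from one of the values $\pm1+O(\eta)$ to the other, with the slope \eqref{slope}. Each of the last two intervals therefore has height $3/2$, and all the others together have height zero, up to errors $C_1\varepsilon+O(\eta)$ with an absolute $C_1$. Above the last interval, $\mathcal U$ is constant up to $O(\eta^2)$, and this constant is $-(-1)^n+O(\eta)$. Hence, with a larger absolute $C_1$,
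$$
\|\mathcal U-(-1)^nU_\triangle\|_{L_1(0,6)}\leqslant C_1\varepsilon+O(\eta).
$$
We fix $\varepsilon$ so that $C_1\varepsilon\leqslant\varepsilon_1/2$. To obtain $U_*$, continue $\mathcal U|_{[0,4]}$ by constants and mollify it at the length $\eta/(4L_0)$. For small $\eta$ it has all the properties required in (B). \qq

\subsection{Initial data. Limit transition on $n$}

\textit{The first flow.} Let $\chi_1$ be a cut-off equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Start from $u=0$, $J=1$ at $n=n_0-k$. For the preliminary steps put, in units of $W_n$,
\begin{align*}
u_{n+1}&=u_n+\chi_1(s/s_n)\big(F_n(u_n)-u_n-\re(B_ne^{ics/T_n})\big),\\
J_{n+1}&=J_n\big(1+\chi_1(s/s_n)(F_n'(u_n)-1)\big).
\end{align*}
With $\omega_n:=-\partial_su_n/J_n$ in the original units, these steps satisfy the hypotheses of Lemma \ref{shape}. Cut off $u_{n_0}$ and $J_{n_0}-1$ between $s_{n_0-k-1}$ and $2s_{n_0-k-1}$. Add to $J_{n_0}$ a small function supported in $(\frac18,\frac14)$, so that $\int(J_{n_0}-1)\,ds=0$. Put $T_*=2\Lambda_{n_0}T_{n_0}$, which is less than $s_{n_0-1}/2$. Then
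$$
h=t+\int_0^sJ_{n_0},\qquad gu=u_{n_0}(s),\qquad v=0,\qquad q=-\partial_su_{n_0}
$$
is a flow on $[-T_*,T_*]$, and its velocity equals $\mathbf e$ near $\Gamma$. We have $g=1+o(1)$ on the support of $u$. The flow satisfies (A) with some constant $M_0(\varepsilon,\eta,k)$ in place of $M$, and it satisfies (B) by Lemma \ref{shape}. Let $\mathbf v_0$ be its velocity at $t=-T_*$. Then
$$
\|\mathbf v_0-\mathbf e\|_{L_2}^2\leqslant C_*W_{n_0}^2s_{n_0-k-1}=o(1).
$$

\textit{The induction.} Apply Theorem \ref{step} repeatedly, with the amplitudes chosen above. By Lemma \ref{shape} it is enough to check (A) for each new flow. The bounds for $u,v,\dd u,\dd v,\omega$ follow from part 2) and $W_{n+1}\geqslant(1+c_0\eta)W_n$, provided $c_0M\geqslant C$. The bound at $\sigma=0$ follows by summing part 1).

For $J$ and $h_x$ we sum the increments of all previous steps at a fixed point. By \eqref{scales}, $MH_n\leqslant T_{n-k-1}$ and $H_{n-1}/H_n\geqslant2M^2$ for large $n_0$. Therefore
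$$
\sum_n\min\Big\{\frac\sigma{T_n},1,\frac{MH_n}\sigma\Big\}\leqslant k+6,\qquad
\sum_n\min\Big\{\frac{M\sigma}{H_n},1,\frac{MH_n}\sigma\Big\}\leqslant6,
$$
while $\sum\ell_n^{-1/4}=o(1)$. Thus $|h_x|\leqslant C\eta\leqslant\frac1{100}$ and $|J|^{\pm1}\leqslant M_0e^{C\eta(k+6)+1}$. The last number does not depend on $M$. We fix $M$ larger than it and than $C/c_0$, and then take $n_0$ large. All the flows are now admissible.

\textit{The limit.} On $[-T_*,-\Lambda_nT_n]$ all flows with index at least $n$ coincide, and $\Lambda_nT_n$ decreases to zero. By Lemma \ref{equiv} they define a smooth solution $\mathbf v$ of \eqref{E1} on $\overline\Omega\times[-T_*,0)$.

Let $\mathbf b=\mathbf v|_{\Gamma^-}$ and $a=\mathbf v\cdot\mathsf n$. By part 1) of Theorem \ref{step}, $\mathbf b-\mathbf e$ and $a-\mathbf e\cdot\mathsf n$ are sums of series converging in every $C^l$ on the \textit{closed} interval $[-T_*,0]$. Their norms are at most
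$$
C_l\sum_{n\geqslant n_0}e^{2ln^5-c_*n^{20}}=o(1).
$$
These functions vanish near $t=-T_*$, so we continue them by zero to $t<-T_*$. We extend them to $t>0$ by Seeley's operator \cite{Se}. It is linear, acts only on $t$ and is bounded in every $C^l$. So it preserves smallness and the relations $\int_\Gamma a=0$, $\mathbf b\cdot\mathsf n=a$. This gives the data and part 1) of Theorem \ref{main}.

For $-\Lambda_nT_n\leqslant t\leqslant-\Lambda_{n+1}T_{n+1}$ the solution is the flow with index $n+1$. By (A), \eqref{flat}, \eqref{slow} and part 2) of Theorem \ref{step},
$$
\tfrac12W_n\leqslant\|\mathbf v(t)\|_{L_\infty}\leqslant C_*W_n .
$$
The lower bound is attained at $x=0$, $s=s_{n-k}$, and these points converge to a point of the inlet. Since $\log W_n\asymp n$ and $\log(1/|t|)\asymp n^2$, we get the stated rate. The circulation along $\Gamma^+$ is zero and $a$ is smooth, so $\|\mathbf v\|_{L_\infty}\leqslant C_p(1+\|\operatorname{rot}\mathbf v\|_{L_p})$ for $p>2$. This proves part 2).

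Finally, let $\mathbf v'\in L_\infty(-T_*,0;W_p^1(\Omega))$, $p>2$, solve the problem with the same data. The difference $\mathbf d=\mathbf v'-\mathbf v$ vanishes on $\Gamma^-$ and is tangent to $\Gamma^+$. Hence, for $t<0$,
$$
\frac d{dt}\|\mathbf d\|_{L_2}^2+\int_{\Gamma^+}a\,|\mathbf d|^2\leqslant2\|\nabla\mathbf v\|_{L_\infty}\|\mathbf d\|_{L_2}^2 .
$$
So $\mathbf v'=\mathbf v$. This is impossible, because $\mathbf v'$ is bounded and $\mathbf v$ is not. Theorem \ref{main} is proved. \qq

\end{document}
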